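\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{question}[subsection]{Question}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\II}{\mathcal{I}}

\begin{document}
\title[Nonnegative scalar curvature and simplicial volume of ends]{Nonnegative scalar curvature on noncompact manifolds and the simplicial volume of their ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

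\begin{abstract}
We prove that the ends of a complete manifold of nonnegative scalar curvature have zero simplicial volume. This holds in every dimension, with no spin condition, no condition on the fundamental group and no further bound on the geometry. As an application, we obtain in each dimension at least four a contractible manifold carrying no complete metric of nonnegative scalar curvature. Up to dimension seven, we show that the ends are cut off by hypersurfaces whose scalar curvature is almost nonnegative in a scale-invariant sense. In particular, a complete oriented $4$-manifold of nonnegative scalar curvature is exhausted by compact domains bounded by graph manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Which noncompact manifolds carry a complete metric of positive scalar curvature? The classical obstructions, which go back to Gromov and Lawson~\cite{GL83}, rely on a large fundamental group or on the presence of two ends. The model case is the cylinder over a closed manifold $N$. Rosenberg and Stolz~\cite{RS94} conjectured that $N$ has a metric of positive scalar curvature whenever $N\times\RR$ has a complete one. Using Callias-type operators, Cecchini proved the index-theoretic counterpart of this conjecture.

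\begin{theorem}[Cecchini, {\cite[Theorem~A]{Cec20}}]\label{T:Cecchini}
Let $M$ be a connected spin manifold and let $N\subset M$ be a closed connected two-sided hypersurface such that $\pi_1(N)\to\pi_1(M)$ is injective. If $M$ carries a complete metric of positive scalar curvature, then the complex Rosenberg index of $N$ vanishes.
\end{theorem}

Cecchini, R\"ade and Zeidler~\cite{CRZ23} later proved the conjecture for orientable $N$ with $4\neq\dim N\leq 6$. Both proofs take place on a manifold partitioned by $N$, and both use the curvature hypothesis on the two sides of $N$. They give no information on the interior of a compact simply connected manifold with connected boundary $N$. Here one is led to the one-sided problem.

\begin{question}\label{Q:end}
Suppose $N\times[0,\infty)$ carries a complete metric of nonnegative scalar curvature. What can be said about $N$?
\end{question}

For \emph{uniformly} positive scalar curvature there are strong restrictions, and they produce contractible manifolds with no such complete metric (see~\cite{CWY20}, \cite{CMM24}). For positive lower bounds of quadratic decay, see~\cite{WZ26}. These restrictions disappear when the lower bound is dropped: the product of a flat torus with a paraboloid has positive scalar curvature, and the cross-section of its end is a torus. Question~\ref{Q:end} was recently studied by Lott~\cite{Lot26}, who observed that the most one can hope for is that $N$ has almost nonnegative scalar curvature in some sense. On $3$-manifolds, obstructions for a single end are due to Wang~\cite{Wan24}, Chodosh, Lai and Xu~\cite{CLX25} and Lott~\cite{Lot26}; see also the theorem on handlebodies quoted in~\cite[Theorem~5.2]{CJJ26}. We do not know of any earlier restriction on $N$ when $\dim N\geq3$.

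Our main theorem gives such a restriction in all dimensions. We write $\|\cdot\|$ for Gromov's $\ell^1$-seminorm on real homology, and $\|N\|$ for the simplicial volume of a closed oriented manifold $N$.

\begin{thmx}\label{T:A}
Let $M$ be a complete connected oriented Riemannian manifold of dimension $n+1\geq3$ whose scalar curvature is nonnegative outside a compact set. Let $K\subset M$ be a compact smooth domain and let $E$ be the closure of a component of $M\setminus K$. Then the class $[\partial E]\in H_n(E;\RR)$ has seminorm zero. In particular, if $M$ is the interior of a compact manifold, then each boundary component has zero simplicial volume.
\end{thmx}

Thus a hyperbolic manifold is never the cross-section of an end of nonnegative scalar curvature, whatever the rest of the manifold is. This has the following consequence.

\begin{corx}\label{C:B}
In every dimension $m\geq4$ there is a compact contractible $m$-manifold whose interior carries no complete metric of nonnegative scalar curvature. There is also a closed aspherical $m$-manifold whose universal cover carries no such metric.
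\end{corx}

To our knowledge these are the first contractible examples of dimension greater than three. Note that the metric on the universal cover is not required to be invariant, or quasi-isometric to an invariant one.

The geometric fact behind Theorem~\ref{T:A} is that the property suggested by Lott holds in the sense of the Yamabe invariant $\sigma$.

\begin{thmx}\label{T:C}
Let $N$ be a closed connected oriented $n$-manifold such that $N\times[0,\infty)$ carries a complete metric of nonnegative scalar curvature.
\begin{enumerate}[label=(\alph*)]
\item If $n\in\{3,5,6\}$, then $\sigma(N)\geq0$.
\item If $n\geq4$, then $\sigma(N\times Y)\geq0$ for every closed connected oriented $5$-manifold $Y$.
\end{enumerate}
\end{thmx}

In dimension four we obtain a structure theorem which needs no tameness assumption. By a \emph{graph manifold} we mean a closed oriented $3$-manifold, possibly reducible, with no hyperbolic piece in its geometric decomposition.

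\begin{thmx}\label{T:D}
A complete connected oriented $4$-manifold whose scalar curvature is nonnegative outside a compact set is exhausted by compact smooth domains all of whose boundary components are graph manifolds.
\end{thmx}

\begin{remark}
For $n\geq4$, the passage from scalar curvature to simplicial volume in Theorem~\ref{T:A} uses Gromov's conjectured integral inequality for \emph{closed} manifolds, proved in the recent preprint~\cite{OAI26} (see Theorem~\ref{T:closed}). The same is true of Corollary~\ref{C:B} for $m\geq5$. Theorems~\ref{T:C} and~\ref{T:D}, and the remaining cases of Theorem~\ref{T:A} and Corollary~\ref{C:B}, do not depend on that preprint.
\end{remark}

\begin{remark}
The cone over any closed manifold satisfies $\scal\geq-C r^{-2}$, so the curvature hypothesis cannot be relaxed to an arbitrary bound of this kind. Part~(a) of Theorem~\ref{T:C} is false for $n=4$: a smooth quintic $N\subset\mathbb{CP}^3$ has $\sigma(N)<0$ by~\cite{LeB96}, while $N\times S^1$ has a metric of positive scalar curvature (see~\cite{Ros07}). Our results do not settle the Rosenberg--Stolz conjecture, and they give no obstruction on $N\times\RR^2$, since $\|N\times S^1\|=0$.
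\end{remark}

Let us describe the proofs. It is easy to find, far out in an end, hypersurfaces whose scalar curvature is at least $-C\lambda^2$ in the spectral sense, with $\lambda$ as small as we like. By scaling, this alone has no topological meaning. What is needed is a bound on the \emph{volume} of the set where the curvature is negative. We obtain it from a positive solution of
\[
\Delta\psi\ =\ \lambda^2\psi .
\]
The flux of $\psi$ bounds the volume of the region where $\psi$ is not too small. On the other hand, using $\psi$ as a weight adds the term $|d\log\psi|^2$ to the scalar curvature. So rapid volume growth forces $\psi$ to decay, and the decay of $\psi$ creates positive curvature.

Up to dimension seven we spend this curvature on the construction of a $\mu$-bubble. In higher dimensions we avoid minimizing hypersurfaces, and hence their singularities. We split a closed $5$-manifold $Y$ into two halves of positive scalar curvature along a hypersurface $L$. We then close up the product of $L$ with a compact part of the end, using one half of $Y$ on each side. Negative curvature appears only where the two metrics on $L$ are interpolated, and this can be done on a set of small volume.

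The weighted scalar curvature we use is Perelman's~\cite{Per02}. The $\mu$-bubbles are due to Gromov~\cite{Gro23}, and we use them in the weighted form of Chodosh and Li~\cite{CL24}. Producing positive scalar curvature by shrinking fibers and handles goes back to~\cite{GL80}. The idea of studying an end through a solution of an elliptic equation is familiar in dimension three, where it is combined with the Gauss--Bonnet theorem on the level sets (see~\cite{MW23}, \cite{CLX25}).

Section~\ref{S:main} fixes the setting and states the two analytic theorems. Section~\ref{S:weight} constructs the weight. The analytic theorems are proved in Sections~\ref{S:bubbles} and~\ref{S:products}. The statements of this introduction are deduced in Section~\ref{S:vanishing}.

\section{Main results}\label{S:main}

\subsection{The negative part of the scalar curvature}
For a function $f$, set $f^-:=\max(-f,0)$. For a closed manifold $Z$ of dimension $d\geq3$, define
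\[
\II(Z)\ :=\ \inf_g\int_Z(\scal_g^-)^{d/2}\,d\vol_g .
\]
This invariant is additive under disjoint unions. If $Z$ is connected, H\"older's inequality and the solution of the Yamabe problem give $\II(Z)=(\sigma(Z)^-)^{d/2}$. We use the following known results.

\begin{theorem}\label{T:closed}
Let $Z$ be a closed oriented manifold of dimension $d\geq3$.
\begin{enumerate}[label=(\alph*)]
\item \emph{(Perelman; see \cite[Section~93]{KL08} and \cite{AIL07})} If $d=3$, then $\II(Z)=6^{3/2}V$, where $V$ is the total volume of the hyperbolic pieces of $Z$.
\item \emph{(Petean--Yun, \cite{PY99})} If $Z'$ is obtained from $Z$ by surgeries of codimension at least three, then $\II(Z')\leq\II(Z)$.
\item \emph{(OpenAI, \cite{OAI26})} There is $a_d>0$, depending only on $d$, such that $\II(Z)\geq a_d\|Z\|$.
\end{enumerate}
\end{theorem}

\subsection{Almost nonnegative hypersurfaces}

\begin{definition}
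An \emph{exterior region} is a complete, connected, noncompact, oriented Riemannian manifold $(E,g)$ with nonempty compact boundary $N$. We write $\dim E=n+1$. A \emph{truncation} of $E$ is a compact connected smooth domain $\Omega\subset E$ containing a neighborhood of $N$. Its \emph{outer boundary} is $\partial\Omega\setminus N$.
\end{definition}

\begin{theorem}\label{T:hypersurfaces}
Let $E$ be an exterior region with $\scal_g\geq0$ and $2\leq n\leq6$. For every $\epsilon>0$ there are a compact smooth domain $\Omega\subset E$ with $\partial\Omega=N\sqcup\Sigma$ and a continuous function $W\colon\Sigma\to[0,\epsilon]$ such that $\int_\Sigma W\leq\epsilon$ and
\begin{equation}\label{eq:spectral}
\int_\Sigma 4|du|^2+(\scal_\Sigma+W)\,u^2\ \geq\ 0\,,\qquad u\in C^\infty(\Sigma).
\end{equation}
\end{theorem}

\begin{remark}
The new point is the integral bound on $W$. Together with $W\leq\epsilon$, it controls the scale-invariant quantity $\int_\Sigma W^{n/2}$. For other $\mu$-bubble exhaustions without uniform positivity, see~\cite{Che26}.
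\end{remark}

\subsection{A substitute for hypersurfaces in high dimensions}\label{SS:Z}
Let $Y$ be a closed connected oriented $5$-manifold. Cutting $Y$ along the level $5/2$ of a self-indexing Morse function gives a decomposition
\[
Y\ =\ Y_0\cup_L Y_1\,,
\]
where both $Y_0$ and $Y_1$ are built from handles of index at most two. In particular, $Y_0$, $Y_1$ and $L$ are connected. Let $\Omega$ be a truncation of an exterior region $E$, with outer boundary $N'$. We define the closed connected $(n+5)$-manifold
\[
Z_\Omega\ :=\ (N\times Y_0)\ \cup_{N\times L}\ (\Omega\times L)\ \cup_{N'\times L}\ (N'\times Y_1)\ \subset\ E\times Y .
\]
It is obtained from $N\times Y$ by replacing $N\times Y_1$ with the rest of the boundary of $\Omega\times Y_1$. Hence $Z_\Omega$ has an orientation for which
\begin{equation}\label{eq:class}
[Z_\Omega]\ =\ [N]\times[Y]\quad\text{in }H_{n+5}(E\times Y;\RR).
\end{equation}
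If $\Omega$ is diffeomorphic to $N\times[0,1]$, then $Z_\Omega$ is diffeomorphic to $N\times Y$.

\begin{theorem}\label{T:products}
Let $E$ be an exterior region with $\scal_g\geq0$ and $n\geq4$, and let $Y$ be as above. For every $\epsilon>0$ there is a compact subset of $E$ such that $\II(Z_\Omega)\leq\epsilon$ for every truncation $\Omega$ containing it.
\end{theorem}

\section{A weight on an exterior region}\label{S:weight}

\subsection{Weighted scalar curvature}
We use the convention $\Delta=\Div\nabla$. For a metric $g$ and a function $v$, the scalar curvature with weight $e^v$ is
\[
S(g,v)\ :=\ \scal_g-2\Delta v-|dv|^2 .
\]
On a closed manifold, integration by parts gives
\begin{equation}\label{eq:groundstate}
\int\big(4|d\phi|^2+S(g,v)\,\phi^2\big)\,e^v\ =\ \int4|du|^2+\scal_g u^2\,,\qquad u=\phi\, e^{v/2}.
\end{equation}

\begin{lemma}\label{L:conformal}
Let $(Z,G)$ be a closed Riemannian manifold of dimension $d\geq3$.
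\begin{enumerate}[label=(\alph*)]
\item Let $W\geq0$ be continuous and suppose that $\int_Z4|du|^2+(\scal_G+W)u^2\geq0$ for all smooth $u$. Then $\II(Z)\leq\int_ZW^{d/2}$.
\item Let $X$ be a vector field and let $P:=\scal_G-2\Div X-|X|^2$. Then $\II(Z)\leq\int_Z(P^-)^{d/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), we may assume that $Z$ is connected and, approximating from above, that $W$ is smooth. The operator $-\frac{4(d-1)}{d-2}\Delta+\scal_G+W$ is nonnegative. Let $u>0$ be its first eigenfunction. The metric $u^{4/(d-2)}G$ has scalar curvature at least $-Wu^{-4/(d-2)}$ and volume element $u^{2d/(d-2)}d\vol_G$. This gives (a). Integrating $|2\nabla u-uX|^2\geq0$, we find
\[
\int_Z4|du|^2+\scal_G u^2\ \geq\ \int_ZPu^2 ,
\]
so (b) follows from (a) with $W=P^-$.
\end{proof}

\subsection{Construction of the weight}\label{SS:weight}
Let $(E,g)$ be an exterior region. Fix a collar $N\times[0,2]$ of its boundary and put $U:=N\times[0,1]$. Since $g$ is complete, we can also fix a smooth proper function
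\[
r\colon E\to[0,\infty)\,,\qquad |dr|\leq1\,,\qquad r=0\text{ on }U .
\]

\begin{lemma}\label{L:weight}
There is a constant $C_0$, depending only on the metric on the collar, with the following property. For every $\lambda\in(0,1]$ there is a smooth function $\psi\colon E\to(0,1]$ with $\Delta\psi=\lambda^2\psi$ and $\psi|_N=1$ such that
\begin{enumerate}[label=(\alph*)]
\item $\int_E\psi\leq C_0\lambda^{-2}$;
\item $\int_{\{\psi>e^{-t}\}}|d\psi|^2/\psi\leq C_0\,t$ for every $t>0$;
\item $\|\log\psi\|_{C^2(U)}\leq C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Exhaust $E$ by increasing truncations $\Omega_j$ containing the collar. Let $\psi_j$ solve $\Delta\psi_j=\lambda^2\psi_j$ on $\Omega_j$, with $\psi_j=1$ on $N$ and $\psi_j=0$ on the outer boundary. By the maximum principle, $0\leq\psi_j\leq\psi_{j+1}\leq1$. By elliptic estimates, the $\psi_j$ converge smoothly on compact sets to a positive solution $\psi$.

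Let $\xi$ be the outward unit normal of $\Omega_j$. Green's formula gives
\[
F_j\ :=\ \int_N\partial_\xi\psi_j\ =\ \int_{\Omega_j}|d\psi_j|^2+\lambda^2\psi_j^2 .
\]
The function $\psi_j$ minimizes the right-hand side among functions with its boundary values. Comparing with a fixed cutoff function supported in the collar, we get $F_j\leq C_0$. Since $\partial_\xi\psi_j\leq0$ on the outer boundary, integrating the equation gives $\lambda^2\int\psi_j\leq F_j$. Multiplying the equation by $\max(t+\log\psi_j,0)$ and integrating gives
\[
\int_{\{\psi_j>e^{-t}\}}|d\psi_j|^2/\psi_j\ \leq\ t\,F_j .
\]
Now (a) and (b) follow from Fatou's lemma.

Finally, let $\psi_*$ solve $\Delta\psi_*=\psi_*$ on $N\times[0,2]$, with the value $1$ on $N\times\{0\}$ and $0$ on $N\times\{2\}$. It is a subsolution of our equation, so $\psi\geq\min_U\psi_*>0$ on $U$. Part (c) follows from the Schauder estimates.
\end{proof}

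From now on, $v:=\log\psi\leq0$. The equation for $\psi$ reads $\Delta v+|dv|^2=\lambda^2$. Therefore
\begin{equation}\label{eq:gain}
S(g,v)\ =\ \scal_g+|dv|^2-2\lambda^2 .
\end{equation}

\section{Weighted $\mu$-bubbles}\label{S:bubbles}
Here we prove Theorem~\ref{T:hypersurfaces}. Throughout, $\lambda\in(0,1/2]$ is a parameter which will tend to zero, $\psi=e^v$ is given by Lemma~\ref{L:weight}, and $C$ denotes constants independent of $\lambda$.

\subsection{The prescribed mean curvature}
Set $a:=1+1/n$ and define $\tau_0>0$ by $\lambda=e^{-a\tau_0}$. Consider the proper function
\[
s\ :=\ -v+\lambda r-\tau_0
\]
on $E$, and the functions of one variable
\[
\eta(s)\ :=\ e^{-as}-e^{s/2}\,,\qquad p(s)\ :=\ e^{-as}+e^{s/2}\ \geq\ 1 .
\]
Fix $T\geq1$, depending only on $n$, such that $\eta^2\geq p^2/a$ for $|s|\geq T$. The mean curvature of a hypersurface with unit normal $\nu$ is $H=\Div\nu$. Let $H_N$ be the mean curvature of $N$ for the normal pointing into $E$, and fix
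\[
K\ >\ \max\big\{8(n+1),\,2\max H_N\big\}.
\]

Choose $R>(\tau_0+T)/\lambda$, so that $s>T$ wherever $r\geq R$. Choose a regular value $R'>R+\pi K/\lambda$ of $r$. There is a smooth function $b\colon[0,R')\to[0,\infty)$ with
\[
b=0\text{ on }[0,R]\,,\qquad 0\leq b'\leq(b^2+\lambda^2)/K\,,\qquad\lim_{t\to R'}b(t)=\infty .
\]
Indeed, take $b=\lambda\tan\theta$, where $\theta$ increases from $0$ to $\pi/2$ on $[R,R']$ and $\theta'\leq\lambda/K$. On $\{r<R'\}$ we define
\[
h\ :=\ K\lambda\,\eta(s)-b(r).
\]
Note that $h\geq0$ exactly where $s\leq0$.

\subsection{The minimizer}
On $N$ we have $s=-\tau_0$, so $h\geq K/2>H_N$. Moreover $\partial_\nu v\leq0$ on $N$, because $v$ attains its maximum there. Thus $H+\partial_\nu v<h$ on $N$. If $R''<R'$ is close enough to $R'$, then $H+\partial_\nu v>h$ on $\{r=R''\}$, for the normal in the direction of increasing $r$.

These are the barrier conditions for the functional
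\[
\mathcal A(\Omega)\ :=\ \int_{\partial^*\Omega\setminus N}\psi\ -\ \int_\Omega h\,\psi\,,
\]
defined on Caccioppoli sets $\Omega\subset\{r\leq R''\}$ which contain a neighborhood of $N$ and avoid a neighborhood of $\{r=R''\}$. This is the usual $\mu$-bubble functional for the metric $\psi^{2/n}g$ and the function $\psi^{-1/n}h$. Since $n\leq6$, it has a minimizer $\Omega$ for which $\Sigma:=\partial\Omega\setminus N$ is a smooth closed hypersurface (see~\cite[Section~5.1]{Gro23}, \cite[Lemma~4.2]{Rad23} and~\cite[Section~3]{CL24}).

Let $\nu$ be the unit normal of $\Sigma$ pointing out of $\Omega$, let $A$ be its second fundamental form and put $x:=\partial_\nu v$. The first and second variation formulas give $H+x=h$ and
\[
\int_\Sigma\Big(|d\phi|^2-\big(|A|^2+\Ric(\nu,\nu)-\nabla^2v(\nu,\nu)+\partial_\nu h\big)\phi^2\Big)\psi\ \geq\ 0\,,\qquad\phi\in C^\infty(\Sigma).
\]
The Gauss equation and the identity $\Delta v=\Delta_\Sigma v+\nabla^2v(\nu,\nu)+Hx$ yield
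\[
2\big(|A|^2+\Ric(\nu,\nu)-\nabla^2v(\nu,\nu)\big)\ =\ S(g,v)-S(g|_\Sigma,v|_\Sigma)+|A|^2+h^2 .
\]
Combining these formulas with~\eqref{eq:groundstate}, we obtain
\begin{equation}\label{eq:stability}
\int_\Sigma4|du|^2+\scal_\Sigma u^2\ \geq\ \int_\Sigma Q\,u^2\,,\qquad Q:=S(g,v)+|A|^2+h^2+2\partial_\nu h\,,
\end{equation}
for all $u\in C^\infty(\Sigma)$.

\begin{lemma}\label{L:Q}
We have $Q\geq0$ where $|s|\geq T$, and $Q\geq-C\lambda^2$ on all of $\Sigma$.
\end{lemma}

\begin{proof}
Put $q:=K\lambda p+b$. Since $|\eta'|\leq2p$ and $|dr|\leq1$,
\[
\partial_\nu h\ \geq\ -K\lambda\eta'x-2K\lambda^2p-b' .
\]
By~\eqref{eq:gain}, $S(g,v)\geq x^2-2\lambda^2$. Also $|A|^2\geq(h-x)^2/n$. Each of the quantities $K\lambda^2p$, $b'$ and $\lambda^2$ is at most $q^2/K$. Hence
\[
Q\ \geq\ a\,x^2+a\,h^2-2x\Big(\frac hn+K\lambda\eta'\Big)-\frac8K\,q^2 .
\]
Because $n\geq2$,
\[
\Big|\frac hn+K\lambda\eta'\Big|\ =\ K\lambda\Big(e^{-as}+\Big(\frac12+\frac1n\Big)e^{s/2}\Big)+\frac bn\ \leq\ q .
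\]
Minimizing over $x$ and using $1/a+8/K\leq1$, we find
\[
Q\ \geq\ a\,h^2-q^2 .
\]
The function $b(r)$ vanishes unless $s>T$, in which case $\eta<0$. So $|h|=K\lambda|\eta|+b$ everywhere. If $|s|\geq T$, it follows that $a\,h^2\geq q^2$ and $Q\geq0$. If $|s|\leq T$, then $q=K\lambda p\leq C\lambda$.
\end{proof}

\begin{lemma}\label{L:area}
$\int_\Sigma\psi\leq C\lambda^{-1}(\tau_0+1)^{1/2}$.
\end{lemma}

\begin{proof}
For a regular value $t\in(0,1)$ of $s$, the set $\{s\leq t\}$ is a competitor. Because of the sign of $h$, we have $\int_\Omega h\psi\leq\int_{\{s\leq0\}}h\psi$. Thus minimality gives
\[
\int_\Sigma\psi\ \leq\ \int_{\{s=t\}}\psi+\int_{\{0<s<1\}}|h|\,\psi .
\]
On $\{0<s<1\}$ we have $|h|\leq C\lambda$ and $\psi>e^{-\tau_0-1}$. Moreover $\psi|ds|\leq|d\psi|+\lambda\psi$. Integrating over $t\in(0,1)$ and using the coarea formula, we get
\[
\int_\Sigma\psi\ \leq\ \int_{\{\psi>e^{-\tau_0-1}\}}|d\psi|+C\lambda\int_E\psi .
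\]
The claim follows from the Cauchy--Schwarz inequality and parts (a) and (b) of Lemma~\ref{L:weight}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:hypersurfaces}}
Take $W:=Q^-$. Inequality~\eqref{eq:spectral} follows from~\eqref{eq:stability}. By Lemma~\ref{L:Q}, $W\leq C\lambda^2$, and $W$ vanishes unless $s<T$. Where $s<T$ we have $\psi>e^{-\tau_0-T}=e^{-T}\lambda^{n/(n+1)}$. By Lemma~\ref{L:area},
\[
\int_\Sigma W\ \leq\ C\lambda^{2-\frac n{n+1}}\int_\Sigma\psi\ \leq\ C\lambda^{\frac1{n+1}}\big(1+|\log\lambda|\big)^{1/2}.
\]
Both bounds on $W$ tend to zero with $\lambda$. \hfill$\square$

\section{Analysis on the product}\label{S:products}
We now prove Theorem~\ref{T:products}. We keep the notation of Subsections~\ref{SS:Z} and~\ref{SS:weight}. The other symbols of Section~\ref{S:bubbles} are given new meanings.

\subsection{Families of metrics on the fiber}
Let $(\Omega,\hat g)$ be a Riemannian manifold and let $(k_x)_{x\in\Omega}$ be a smooth family of metrics on $L$. Let $G:=\hat g+k_x$ on $\Omega\times L$. We write $|dk|^2:=\sum_i|\partial_{e_i}k|_k^2$, where $(e_i)$ is an orthonormal frame of $\Omega$. Define $J\colon\Omega\times L\to\RR$ by $d\vol_{k_x}=e^{J}d\mu$, where $\mu$ is a fixed smooth measure on $L$. We denote by $\nabla_\Omega$ and $\Delta_\Omega$ the gradient and the Laplacian in the variable $x$.

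\begin{lemma}\label{L:family}
For $\hat v\in C^\infty(\Omega)$, the vector field $X:=\nabla_\Omega(\hat v-J)$ satisfies
\[
\scal_G-2\Div_GX-|X|^2\ =\ S(\hat g,\hat v)+\scal_{k_x}-\tfrac14|dk|^2 .
\]
\end{lemma}

\begin{proof}
The projection to $\Omega$ is a Riemannian submersion with integrable horizontal distribution. The second fundamental form of the fibers has squared norm $\frac14|dk|^2$, and their mean curvature vector is $-\nabla_\Omega J$. O'Neill's formula \cite[Corollary~9.37]{Bes87} gives
\[
\scal_G\ =\ \scal_{\hat g}+\scal_{k_x}-\tfrac14|dk|^2-2\Delta_\Omega J-|\nabla_\Omega J|^2 .
\]
Also $\Div_GX=\Delta_\Omega(\hat v-J)+\langle\nabla_\Omega J,X\rangle$. The lemma follows, since $\nabla_\Omega J+X=\nabla\hat v$.
\end{proof}

\subsection{The metrics on the two halves of $Y$}
The handles of $Y_0$ and $Y_1$ have codimension at least three. By Gajer's form of the surgery theorem~\cite{Gaj87}, a compact manifold built from such handles has a metric of positive scalar curvature which is a product near the boundary. Fix such metrics $\gamma_i$ on $Y_i$, scaled so that $\scal_{\gamma_i}\geq1$. The induced metrics $\ell_0$ and $\ell_1$ on $L$ also have scalar curvature at least $1$.

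Join them by a smooth path of metrics $(\ell_t)_{t\in\RR}$ with $\ell_t=\ell_0$ for $t\leq0$ and $\ell_t=\ell_1$ for $t\geq1$. No sign condition is imposed along the path. Fix $T\geq1$ such that
\begin{equation}\label{eq:T}
|\partial_t\ell_t|_{\ell_t}\ \leq\ T/5\qquad\text{for all }t .
\end{equation}

\subsection{The metric on $Z_\Omega$}
Let $\lambda\in(0,1)$ and let $\psi=e^v$ be given by Lemma~\ref{L:weight}. Define $\tau_0$ and $R$ by
\[
\lambda\ =\ e^{-2\tau_0/5}\,,\qquad R\ =\ (\tau_0+T)/\lambda .
\]
We assume that $\lambda$ is so small that $\tau_0\geq C_0+1$. Let $\Omega$ be any truncation containing $\{r\leq R+3/\lambda\}$, and let $U'\subset\Omega$ be a collar of its outer boundary $N'$ on which $r>R+2/\lambda$.

Choose a metric $\hat g$ on $\Omega$ which equals $g$ outside $U\cup U'$ and is a product near $\partial\Omega$. Choose a smooth function $\chi\colon\Omega\to[0,1]$ which equals $1$ outside $U\cup U'$ and vanishes near $\partial\Omega$. On $U$, we make both choices independently of $\lambda$ and $\Omega$. Set
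\[
\hat v\ :=\ \chi v\,,\qquad\tau\ :=\ -\hat v+\lambda r\,,\qquad t\ :=\ (\tau-\tau_0)/T .
\]
Then $0\leq\tau\leq C_0$ on $U$, and $t\geq1$ wherever $r\geq R$.

Let $m\colon\RR\to\RR$ be a smooth function with $0\leq m'\leq1$ which is the identity on $(-\infty,\tau_0-1]$ and is constant on $[\tau_0,\infty)$. This constant lies in $[\tau_0-1,\tau_0]$. For $\delta\in(0,1)$, let $\beta\colon[0,\infty)\to[\delta,1]$ be smooth with
\[
\beta=1\text{ on }[0,R]\,,\qquad\beta=\delta\text{ on }[R+2/\lambda,\infty)\,,\qquad|\beta'|\leq\lambda .
\]
For a constant $K\geq3$, we define the family of metrics
\[
k_x\ :=\ \rho(x)^2\,\ell_{t(x)}\,,\qquad\rho\ :=\ K^{-1}e^{2m(\tau)/5}\,\beta(r).
\]
Since $m\leq\tau_0$, we have
\begin{equation}\label{eq:rho}
\rho^{-1}\ \geq\ K\lambda/\beta(r)\ \geq\ K\lambda .
\end{equation}

Near $N$ we have $k_x=K^{-2}\ell_0$. On $\{r\geq R+2/\lambda\}$ we have $k_x=\rho_1^2\ell_1$, for a constant $\rho_1\leq\delta/(K\lambda)$. Therefore the metrics
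\[
\hat g|_N+K^{-2}\gamma_0\ \text{ on }N\times Y_0,\qquad\hat g+k_x\ \text{ on }\Omega\times L,\qquad\hat g|_{N'}+\rho_1^2\gamma_1\ \text{ on }N'\times Y_1
\]
fit together to a smooth metric $G$ on $Z_\Omega$. The vector field $X$ of Lemma~\ref{L:family} vanishes near $\partial\Omega\times L$, and we extend it by zero to $Z_\Omega$. Put
\[
P\ :=\ \scal_G-2\Div_GX-|X|^2 .
\]

\begin{lemma}\label{L:P}
One can choose $K$ independently of $\lambda$ and $\Omega$, and then $\delta$, so that the following holds. We have $P\geq0$ outside $\{0<t<1\}\times L$, and $P\geq-C\lambda^2$ everywhere, with $C$ independent of $\lambda$ and $\Omega$.
\end{lemma}

\begin{proof}
On $\Omega\times L$, Lemma~\ref{L:family} gives
\begin{equation}\label{eq:P}
P\ =\ S(\hat g,\hat v)+\rho^{-2}\scal_{\ell_t}-\tfrac14|dk|^2 .
\end{equation}
Since $\dim L=4$, we have
\begin{equation}\label{eq:dk}
\tfrac12|dk|\ \leq\ 2\,|d\log\rho|+\tfrac12|\partial_t\ell_t|_{\ell_t}\,|dt| .
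\end{equation}
We examine four regions.

(\emph{The inner collar and the inner cap}). On $U$ we have $t\leq0$ and $\rho^{-1}\geq Ke^{-2C_0/5}$. By Lemma~\ref{L:weight}(c), the functions $S(\hat g,\hat v)$ and $|dk|$ are bounded on $U$ independently of $\lambda$, $\Omega$ and $K$. On $N\times Y_0$ we have $P\geq\scal_{\hat g|_N}+K^2$. We fix $K\geq3$ so large that $P\geq0$ on both sets.

(\emph{The region $\{r\leq R\}\setminus U$}). Here $\hat g=g$, $\hat v=v$ and $\beta=1$. From~\eqref{eq:T} and~\eqref{eq:dk},
\[
\tfrac14|dk|^2\ \leq\ \Big(\frac45+\frac1{10}\Big)^2|d\tau|^2\ \leq\ \frac{81}{100}\big(|dv|+\lambda\big)^2\ \leq\ |dv|^2+5\lambda^2 .
\]
The term $|dv|^2$ is exactly the one gained in~\eqref{eq:gain}. Since $\scal_g\geq0$, formula~\eqref{eq:P} gives
\[
P\ \geq\ \rho^{-2}\scal_{\ell_t}-7\lambda^2 .
\]
If $t\notin(0,1)$, the right-hand side is at least $(K^2-7)\lambda^2>0$ by~\eqref{eq:rho}. If $t\in(0,1)$, then $m(\tau)\geq\tau_0-1$, so $\rho^{-1}\leq e^{2/5}K\lambda$ and $P\geq-C\lambda^2$.

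(\emph{The region $\{R\leq r\leq R+2/\lambda\}$}). Here $\hat g=g$, $\hat v=v$, $\ell_t=\ell_1$, and $m(\tau)$ is constant. So $\frac14|dk|^2\leq4\lambda^2/\beta^2$. By~\eqref{eq:gain} and~\eqref{eq:rho},
\[
P\ \geq\ -2\lambda^2+(K^2-4)\lambda^2/\beta^2\ >\ 0 .
\]

(\emph{The region $\{r\geq R+2/\lambda\}$ and the outer cap}). On the first set $dk=0$ and $P\geq S(\hat g,\hat v)+\rho_1^{-2}$. On $N'\times Y_1$ we have $P\geq\scal_{\hat g|_{N'}}+\rho_1^{-2}$. The functions $S(\hat g,\hat v)$ and $\scal_{\hat g|_{N'}}$ are bounded and do not depend on $\delta$. Hence $P\geq0$ on both sets if $\delta$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{T:products}}
The set $B:=\{0<t<1\}\subset\Omega$ is disjoint from $U\cup U'$. On it, $\psi\geq e^{-\tau}>e^{-T}\lambda^{5/2}$. By Lemma~\ref{L:weight}(a),
\[
\vol_g(B)\ \leq\ C\lambda^{-9/2}.
\]
By~\eqref{eq:rho}, each fiber $(L,k_x)$ has volume at most $C\lambda^{-4}$. Lemmas~\ref{L:conformal}(b) and~\ref{L:P} now give
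\begin{equation}\label{eq:final}
\II(Z_\Omega)\ \leq\ \int_{B\times L}(P^-)^{\frac{n+5}2}\ \leq\ C\,\lambda^{n+5}\,\lambda^{-9/2}\,\lambda^{-4}\ =\ C\lambda^{n-7/2}.
\end{equation}
Since $n\geq4$, the right-hand side tends to zero with $\lambda$. \hfill$\square$

\begin{remark}
The constant in~\eqref{eq:final} depends only on $Y$ and on the metric on the collar of $N$, and the inequality $\scal_g\geq0$ was used only on $\{r\leq R+2/\lambda\}$. So the obstruction is already visible at a finite distance from $N$.
\end{remark}

\section{The vanishing theorem and its consequences}\label{S:vanishing}

\subsection{Low-dimensional hypersurfaces}\label{SS:low}
Let $\Sigma$ and $W$ be given by Theorem~\ref{T:hypersurfaces}. If $3\leq n\leq6$, Lemma~\ref{L:conformal}(a) gives
\begin{equation}\label{eq:ISigma}
\II(\Sigma)\ \leq\ \int_\Sigma W^{n/2}\ \leq\ \epsilon^{n/2}.
\end{equation}
Suppose $n=3$. The volumes of complete hyperbolic $3$-manifolds have a positive lower bound. By Theorem~\ref{T:closed}(a), every component of $\Sigma$ is therefore a graph manifold when $\epsilon$ is small. In particular $\|\Sigma\|=0$, by~\cite{Gro82} and~\cite{Som81}.

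Suppose $n=2$. Testing~\eqref{eq:spectral} with the characteristic function of a component $\Sigma_i$ gives $4\pi\chi(\Sigma_i)\geq-\epsilon$. For small $\epsilon$, every component is a sphere or a torus, and again $\|\Sigma\|=0$.

\subsection{Proof of Theorem~\ref{T:D}}
Every compact subset of the manifold lies in a compact smooth domain $K$ such that the scalar curvature is nonnegative outside $K$ and no component of the complement is bounded. The closures of these finitely many components are exterior regions. Add to $K$ the domain given by Theorem~\ref{T:hypersurfaces} in each of them, with $\epsilon$ as in Subsection~\ref{SS:low}. The resulting domain is bounded by graph manifolds. \hfill$\square$

\subsection{Proof of Theorem~\ref{T:A}}
Enlarge $K$ to a compact smooth domain $K'$ outside of which the scalar curvature is nonnegative. In $H_n(E;\RR)$, the class $[\partial E]$ is the sum of the classes $[\partial E']$, where $E'$ runs over the closures of the unbounded components of $E\setminus K'$. Continuous maps do not increase the seminorm. So it is enough to show that $[N]\in H_n(E;\RR)$ has seminorm zero when $E$ is an exterior region with boundary $N$ and $\scal_g\geq0$.

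If $n\leq3$, this follows from Subsection~\ref{SS:low}, since $\Sigma$ is homologous to $N$.

If $n\geq4$, let $Y$ be a closed connected oriented hyperbolic $5$-manifold. Then $\|Y\|>0$, and the product inequality $\|[N]\|\,\|Y\|\leq\|[N]\times[Y]\|$ holds (see~\cite{Gro82}). By~\eqref{eq:class} and Theorem~\ref{T:closed}(c), every truncation $\Omega$ satisfies
\[
\|[N]\|\,\|Y\|\ \leq\ \|Z_\Omega\|\ \leq\ a_{n+5}^{-1}\,\II(Z_\Omega).
\]
By Theorem~\ref{T:products}, the right-hand side can be made arbitrarily small. Hence $\|[N]\|=0$.

For the last assertion of the theorem, take $E\cong N\times[0,\infty)$, where $N$ is a boundary component. The seminorm of $[N]$ in $E$ is then the simplicial volume of $N$. \hfill$\square$

\subsection{Proof of Theorem~\ref{T:C}}
Let $E=N\times[0,\infty)$. For part (b), apply Theorem~\ref{T:products} to the truncations $N\times[0,j]$. For these, $Z_\Omega\cong N\times Y$, so $\II(N\times Y)=0$.

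We turn to part (a). If $n=3$, then $\|N\|=0$ by Subsection~\ref{SS:low}. So $N$ has no hyperbolic piece (see~\cite{Som81}), and $\II(N)=0$ by Theorem~\ref{T:closed}(a).

Let $n\in\{5,6\}$ and take $\Omega$ and $\Sigma$ from Theorem~\ref{T:hypersurfaces}. After discarding the components of $\Omega$ that do not contain $N$, inequality~\eqref{eq:ISigma} still holds. The projection $\pi\colon\Omega\to N$ is a retraction, and $T\Omega\cong\pi^*(TN\oplus\RR)$. Since $n\geq5$, interior surgeries turn $\Omega$ into a bordism from $\Sigma$ to $N$ into which $N$ includes $2$-connectedly. By handle trading, $N$ is then obtained from $\Sigma$ by surgeries of codimension at least three (see~\cite[Section~6]{EF21}; the same argument is used in~\cite[Section~4]{CRZ23}). Theorem~\ref{T:closed}(b) gives $\II(N)\leq\epsilon^{n/2}$ for every $\epsilon>0$. \hfill$\square$

\subsection{Proof of Corollary~\ref{C:B}}
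We first check that for each $m\geq4$ there is a compact contractible smooth $m$-manifold $V$ with $\|\partial V\|>0$.

For $m=4$, perform $1/j$-surgery on a hyperbolic slice knot, such as the stevedore knot. The result bounds a contractible manifold by~\cite{Gor75}, and it is hyperbolic for large $j$ by Thurston's Dehn surgery theorem. For $m=5$, Ratcliffe and Tschantz~\cite{RT05} constructed homology $4$-spheres by Dehn filling a hyperbolic manifold. Infinitely many of them have positive simplicial volume, by~\cite{FM11}. For $m\geq6$, smooth homology $(m-1)$-spheres of positive simplicial volume were constructed by Nabutovsky and Weinberger~\cite{NW00}. By~\cite[Theorem~3]{Ker69}, a smooth homology sphere of dimension at least four bounds a contractible manifold, possibly after a connected sum with a homotopy sphere. This operation does not change the simplicial volume.

By Theorem~\ref{T:A}, the interior of $V$ has no complete metric of nonnegative scalar curvature.

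Now apply the reflection group construction of Davis~\cite{Dav83} with chamber $V$. It gives a closed smooth aspherical $m$-manifold whose universal cover $M$ is a locally finite union of copies $V=V_0,V_1,V_2,\dots$ of $V$ with disjoint interiors. These can be ordered so that each $V_j$, $j\geq1$, meets $V_0\cup\dots\cup V_{j-1}$ in a disc in its boundary. Being contractible, $V_j$ retracts onto this disc. Composing these retractions, we get a retraction of $E:=M\setminus\operatorname{int}V$ onto $\partial V$. Hence $[\partial V]$ has positive seminorm in $H_{m-1}(E;\RR)$. After rounding the corners of $V$, Theorem~\ref{T:A} shows that $M$ has no complete metric of nonnegative scalar curvature. \hfill$\square$

\end{document}
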